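\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Badly approximable and equidistributing matrices]
{Simultaneously badly approximable and equidistributing matrices for different weights}
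\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given countably many weights and one further weight, we consider the
$m\times n$ matrices that are badly approximable for each of the former and have
an equidistributing orbit in the space of lattices for the latter. We show that
they form a set of full Hausdorff dimension. In particular, Schmidt's conjecture
on weighted badly approximable points holds for systems of linear forms of every
size.
\end{abstract}

\maketitle

\section{Introduction}

The Diophantine properties of a matrix are reflected in the orbits of a lattice
under diagonal flows. Let $\cM$ be the space of real $m\times n$ matrices, let
$d=m+n$, and let $X=\SL_d(\R)/\SL_d(\Z)$, with Haar probability measure $m_X$.
A \emph{weight} is a pair $w=(r,s)\in\R_{>0}^m\times\R_{>0}^n$ with
$\sum r_i=\sum s_j=1$. Put
\[
 g_w^t=\diag(2^{r_1t},\dots,2^{r_mt},2^{-s_1t},\dots,2^{-s_nt}),\qquad
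 u(Y)=\begin{pmatrix}I_m&Y\\0&I_n\end{pmatrix}.
\]
We write $Bad(w)$ for the set of $Y\in\cM$ for which the orbit
$\{g_w^tu(Y)\Z^d: t\geq0\}$ is bounded. By the correspondence of Dani and
Kleinbock \cite{K}, these are the matrices with
\[
 \inf_{p\in\Z^m,\ q\in\Z^n\setminus\{0\}}\
 \max_i|(Yq+p)_i|^{1/r_i}\cdot\max_j|q_j|^{1/s_j}>0 .
\]
We write $Eq(w)$ for the set of $Y$ for which the same orbit equidistributes with
respect to $m_X$. The set $Eq(w)$ has full measure. The set $Bad(w)$ is null, but
Kleinbock and Weiss \cite{KW2} showed that it is \emph{thick}: it meets every
nonempty open set in a set of Hausdorff dimension $mn$.

Now let several weights act at once. Can one matrix be badly approximable for all
of them? For pairs of numbers and two weights this is Schmidt's conjecture
\cite{S}, proved by Badziahin, Pollington and Velani \cite{BPV}. After further
work of An \cite{An}, Beresnevich \cite{B} and Yang \cite{Y}, it was shown by
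Beresnevich, Nesharim and Yang \cite{BNY} that $Bad(w)$ is hyperplane absolute
winning when $\min(m,n)=1$. Countable intersections are then thick. For general
matrices the games of \cite{KW2} depend on the weight and do not give
intersections. A positive answer is predicted by a conjecture of An, Guan and
Kleinbock \cite{AGK}, but we know of no proof.

One may also prescribe opposite behaviour for different flows. Bergelson,
Einsiedler and Tseng \cite{BET} treated two elements of a Cartan action on certain
compact higher rank spaces. They found a set of full dimension whose points have
a dense orbit under one element and a nondense orbit under the other; see also
Shi and Tseng \cite{ST}. Their use of measure rigidity gives density, but not
equidistribution. Equidistribution was obtained for noncommuting toral maps with
different weak stable subspaces by Lytle and Maier \cite{LM} and by Einsiedler and
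Maier \cite{EM}. Our flows commute, and every one of them expands all directions
in $\cM$. Nevertheless both requirements can be met together.

\begin{theorem}\label{main}
Let $mn\geq2$, let $W$ be a finite or countable set of weights, and let
$w'\notin W$ be another weight. Then
\[
 Eq(w')\cap\bigcap_{w\in W}Bad(w)
\]
is thick in $\cM$.
\end{theorem}

Clearly $w'\notin W$ is necessary. No separation is required, so $W$ may be dense
in the set of all weights. Since there are uncountably many choices for $w'$, we
obtain Schmidt's conjecture for systems of linear forms.

\begin{theorem}\label{schmidt}
Let $mn\geq2$. For every finite or countable set $W$ of weights,
$\bigcap_{w\in W}Bad(w)$ is thick in $\cM$.
\end{theorem}

To our knowledge Theorem~\ref{schmidt} is new for $\min(m,n)\geq2$, and
Theorem~\ref{main} is new already for two weights in the plane.

The plan of the proof comes from Einsiedler and Maier \cite{EM}. They play an
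avoidance game timed by a dominating rate of expansion. They obtain
equidistribution from near orthogonality of distant scales, following Chaika and
Eskin \cite{CE}. On the torus a weak stable direction keeps the two tasks apart.
We have no such direction, and separate the tasks in time instead. For each
$w\neq w'$ there is an entry of $Y$ whose digits matter to $g_{w'}$ long before
they matter to $g_w$. The game for $w$ can therefore be played without looking at
the recent digits of that entry. This turns out to be enough for equidistribution.

\subsection{Outline of paper}

Section 2 collects the results we quote and introduces cells and dominating
entries.

In Section 3 we play the game and construct a measure of large dimension carried
by $\bigcap_{w\in W}Bad(w)$. The use of auxiliary diagonal elements and of a chain
of scales is taken from Beresnevich, Nesharim and Yang \cite{BNY}. The Pl\"ucker
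relations allow us to apply it to matrices. The delayed removal of bad sets is in
the spirit of Peres and Schlag \cite{PS}.

In Section 4 we prove that almost every point for this measure lies in $Eq(w')$.
Where \cite{EM} uses Poincar\'e recurrence, we use the Cauchy--Schwarz inequality
for Gowers' box norm \cite{G} together with mixing, as in the method of Venkatesh
\cite{V}. The passage from conditional measures to single orbits is also familiar
from Hochman and Shmerkin \cite{HS}.

The last section lists what remains open.

\section{Preliminaries}

Let $\cE$ be the set of entries $e=(i,j)$ of an $m\times n$ matrix, and let
$N=mn\geq2$. Let $E_e\in\cM$ be the elementary matrix of the entry $e$.
Conjugation by $g_w^t$ multiplies the entry $e$ of $Y$ in $u(Y)$ by
$2^{\lambda_e(w)t}$, where $\lambda_{(i,j)}(w)=r_i+s_j$. Constants implied by
$\ll$ depend only on $m$, $n$ and any subscripts.

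\subsection{Lattices, nondivergence and mixing}

On $\bigwedge^j\R^d$ we use the supremum norm $|\cdot|$ in the standard basis.
Let $\cV_j$ be the set of nonzero products $v_1\wedge\dots\wedge v_j$ with
$v_i\in\Z^d$. Let $\sys(x)$ be the length of a shortest nonzero vector of a
lattice $x$. By Mahler's criterion, a subset of $X$ is bounded exactly when $\sys$
is bounded away from zero on it. By Minkowski's theorem,
\begin{equation}\label{mink}
 \sys(h\Z^d)^j\ll|hv|\qquad(h\in\GL_d(\R),\ v\in\cV_j).
\end{equation}
Put $\tau(w)=\min\{r_1,\dots,r_m,s_1,\dots,s_n\}$. The next lemma is due to
Kleinbock and Weiss \cite{KW1}.

\begin{lemma}\label{expand}
Let $B\subset\cM$ be a box with nonempty interior. For $0<j<d$,
$v\in\bigwedge^j\R^d$ and $t\geq0$ we have
$\sup_{Y\in B}|g_w^tu(Y)v|\gg_B2^{\tau(w)t}|v|$.
\end{lemma}

\begin{proof}
The vectors fixed by $u(\cM)$ are spanned by the basis vectors whose index set is
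contained in, or contains, $\{1,\dots,m\}$. These are expanded by at least
$2^{\tau(w)t}$. Let $\pi$ be the coordinate projection onto their span. If $v\ne0$,
then the span of $u(B)v$ is invariant under the unipotent group $u(\cM)$, so it
contains a nonzero fixed vector. Hence $v\mapsto\sup_{Y\in B}|\pi u(Y)v|$ is a
norm, and the lemma follows.
\end{proof}

A measure $\nu$ on a metric space is \emph{$D$-Federer} if $\nu(3B)\leq D\nu(B)$
for all balls $B$ centred in $\supp\nu$. A function $\varphi$ is
\emph{$(C,\alpha)$-good} if for all such balls and all $\varepsilon>0$
\[
 \nu\bigl\{x\in B:|\varphi(x)|<\varepsilon\sup\nolimits_{B\cap\supp\nu}|\varphi|\bigr\}
 \leq C\varepsilon^\alpha\nu(B).
\]
We use quantitative nondivergence, due to Kleinbock and Margulis \cite{KM1}, in
the form given by Kleinbock and Tomanov \cite{KT}.

\begin{theorem}\label{qnd}
Let $\nu$ be a $D$-Federer measure on a Besicovitch metric space, let $B$ be a ball
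centred in $\supp\nu$, and let $h$ be a continuous map from the space to
$\GL_d(\R)$. Suppose that for all $1\leq j\leq d$ and $v\in\cV_j$ the Euclidean
norm of $h(\cdot)v$ is $(C,\alpha)$-good and has supremum at least $c>0$ on
$B\cap\supp\nu$. Then for all $\varepsilon>0$
\[
 \nu\{x\in B:\sys(h(x)\Z^d)<\varepsilon\}\leq C'\varepsilon^\alpha\nu(B),
\]
where $C'$ depends only on $d,D,C,\alpha,c$ and the Besicovitch constant.
\end{theorem}

Polynomials of bounded degree are uniformly good for Lebesgue measure \cite{KM1}.
After an affine change of variables we therefore get the following special case.

\begin{lemma}\label{lebqnd}
There is $\alpha=\alpha(m,n)>0$ with the following property. Let $B\subset\cM$ be
a box, some of whose sides may be points. Let $h(Y)=g_1u(Y)g_2$ with
$g_1,g_2\in\GL_d(\R)$. If $\sup_{Y\in B}|h(Y)v|\geq1$ for all $1\leq j\leq d$ and
$v\in\cV_j$, then the proportion of $Y\in B$ with $\sys(h(Y)\Z^d)<\varepsilon$ is
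$\ll\varepsilon^\alpha$.
\end{lemma}

For $\varphi\in C_c^\infty(X)$ let $\cS(\varphi)$ be the largest supremum norm of
a derivative of $\varphi$ of order at most $\ell$, with respect to a fixed basis of
the Lie algebra. For a suitable $\ell=\ell(m,n)$ we have exponential mixing
\cite{KM2} and effective equidistribution of expanding translates
\cite[Theorem 1.3]{KM3}. The dependence on $\varphi$ in (b) is the one given by the
proof in \cite{KM3}; see also \cite{BG}.

\begin{theorem}\label{mixing}
There is $c_1=c_1(m,n)\in(0,\frac12]$ such that the following hold for all
$\varphi,\varphi'\in C_c^\infty(X)$.
\begin{enumerate}
\item[(a)] For $g\in\SL_d(\R)$,
\[
 \Bigl|\int\varphi(gx)\varphi'(x)\,dm_X-\int\varphi\,dm_X\int\varphi'\,dm_X\Bigr|
 \ll\|g\|^{-c_1}\cS(\varphi)\cS(\varphi').
\]
\item[(b)] For $\psi\in C_c^\infty(\cM)$, a compact set $\cK\subset X$, $y\in\cK$
and $T\geq0$,
\[
 \Bigl|\int\psi(Z)\varphi(g_w^Tu(Z)y)\,dZ-\int\psi\,dZ\int\varphi\,dm_X\Bigr|
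 \ll_{\psi,\cK}2^{-c_1\tau(w)T}\cS(\varphi).
\]
\end{enumerate}
\end{theorem}

\subsection{Cells and dominating entries}\label{sec:cells}

From now on $w'$ is fixed, $\beta_e=\lambda_e(w')$ and $\beta=\min_e\beta_e$. We
also fix a real number $\sigma$, and put $b=g_{w'}^\sigma$. We will impose finitely
many lower bounds on $\sigma$, each depending only on $m$, $n$ and $w'$.

A \emph{cell of level $k$} is a closed dyadic box in $\cM$ whose side in the entry
$e$ has length $2^{-\lfloor\sigma\beta_ek\rfloor}$. Its \emph{children} are the
cells of level $k+1$ inside it. A child is specified by one subinterval in each
entry $e$, which we call the \emph{digit} of level $k+1$ of that entry.

Fix any cell $B_0$, of level $k_0\geq0$. Let $\Omega$ be the space of all choices
of digits of levels $k>k_0$. Each $\omega\in\Omega$ determines a nested sequence of
cells and a point $Y=Y(\omega)\in B_0$. We identify cells with cylinder sets. Let
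$\cF_k$ be the algebra generated by the cells of level $k$. Let $\PP$ be the
measure for which all digits are independent and uniform. It corresponds to
normalized Lebesgue measure on $B_0$.

Let $w\neq w'$. The numbers $\lambda_e(w)$ determine $w$, and their sum is $d$. So
the ratios $\beta_e/\lambda_e(w)$ are not all equal. Let $\rho=\rho(w)$ be the
smallest ratio and put $a=a_w=g_w^{\rho\sigma}$. We choose a \emph{dominating
entry} $e_w$ and a \emph{free entry} $e_w'$ such that
\begin{equation}\label{rates}
 \rho\lambda_e(w)\leq\beta_e\ \text{ for all }e,\qquad
 \rho\lambda_{e_w}(w)=\beta_{e_w},\qquad
 \rho\lambda_{e'_w}(w)<\beta_{e'_w}.
\end{equation}

A probability measure $\mu$ on $\Omega$ is \emph{balanced} if every cell of
positive measure distributes its mass uniformly over at least half of its
children.

\begin{lemma}\label{balanced}
Let $\sigma$ be large and $\mu$ balanced.
\begin{enumerate}
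\item[(a)] A Borel set that contains $Y(\omega)$ for $\mu$-almost every $\omega$
has Hausdorff dimension at least $N-1/(\sigma\beta)$.
\item[(b)] There are $C,\alpha'>0$ with the following property. If $g\in\SL_d(\R)$
and $\sup_{Y\in B_0}|gu(Y)v|\geq1$ for all $0<j<d$ and $v\in\cV_j$, then
$\mu\{\sys(gu(Y)\Z^d)<\varepsilon\}\leq C\varepsilon^{\alpha'}$ for all
$\varepsilon>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a cell of positive measure and let $0<\varepsilon<1$. Take the least $i$
with $2^{-\sigma\beta i}\leq\varepsilon$. If $B$ is rescaled to the unit cube, its
descendants $i$ levels down have sides at most $2\varepsilon$. For each such
descendant $B'$,
\begin{equation}\label{dom}
 \mu(B'\mid B)\leq2^i\,\PP(B'\mid B)\leq2\varepsilon^{-1/(\sigma\beta)}\,\PP(B'\mid B).
\end{equation}
With $B=B_0$ this shows that balls of radius $\varepsilon$ have mass
$O(\varepsilon^{N-1/(\sigma\beta)})$. The mass distribution principle gives (a).

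For (b), give two points of $\Omega$ the distance $4^{-k}$, where $k$ is the last
level at which their cells agree. This is an ultrametric, hence Besicovitch, and
its balls are the cells. The measure $\mu$ is Federer, because it is balanced and
the number of children is bounded. Let $P$ be a polynomial of degree at most $2d$
with $\sup_B|P|=1$. Its gradient on the rescaled cell is $\ll1$. So $|P|\ll\varepsilon$
on every descendant $B'$ that meets $\{|P|<\varepsilon\}$. These descendants fill a
proportion $\ll\varepsilon^{\alpha_0}$ of $B$, where $\alpha_0=\alpha_0(m,n)>0$. If
$\sigma\beta\geq2/\alpha_0$, then \eqref{dom} gives
\[
 \mu(|P|<\varepsilon\mid B)\ll\varepsilon^{\alpha_0/2}.
\]
Thus $P$ is good for $\mu$, and its supremum on $B\cap\supp\mu$ is $\gg1$. Apply
this to the squared Euclidean norms of $gu(Y)v$ and use Theorem~\ref{qnd}.
\end{proof}

\begin{definition}
A \emph{blind strategy} is a family of $\cF_k$-measurable functions
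$A_k^e:\Omega\to\{0,1\}$, for $k>k_0$ and $e\in\cE$, with the two properties below.
Here a cell of level $k$ is called \emph{alive} if $A^e_i=1$ on it for all $e$ and
all $k_0<i\leq k$.
\begin{enumerate}
\item[(i)] $A_k^e$ does not depend on the digits of the entry $e$ of levels greater
than $k-\sqrt k$.
\item[(ii)] At least half of the children of every alive cell are alive.
\end{enumerate}
The \emph{measure of the strategy} is the balanced measure that distributes the
mass of each alive cell uniformly over its alive children.
\end{definition}

One may think of $N$ players who can veto children. Player $e$ is not shown the
recent digits of the entry $e$.

\section{Bounded orbits}

This section proves the first half of Theorem~\ref{main}.

\begin{theorem}\label{bounded}
If $\sigma$ is large, there is a blind strategy whose measure $\mu$ satisfies
$Y\in\bigcap_{w\in W}Bad(w)$ almost surely.
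\end{theorem}

\subsection{Safe faces}

Fix $w\in W$ and put
\[
 K=2d,\qquad\delta=\frac1{8d},\qquad Q_l=2^{\sigma\beta l}.
\]
We consider integers $t\geq1$ with $t^*:=\lfloor t-2\sqrt t\rfloor\geq k_0$, and
integers $1\leq l\leq\sqrt t$. The \emph{frozen value} of $\omega$ at time $t$ is
the left endpoint of the side, in the free entry, of its cell of level $t^*$. The
\emph{face} $F_{t,l}(\omega)$ is the cell of level $t-l$ of $\omega$, with the side
in the free entry replaced by the frozen value.

Let $Y'$ be obtained from $Y(\omega)$ by replacing the free entry with the frozen
value. Then $Y'\in F_{t,l}(\omega)$. The strict inequality in \eqref{rates} gives
$c>0$, depending on $w$, such that for all large $t$
\begin{equation}\label{freeze}
 a^tu(Y')=u(zE_{e'_w})\,a^tu(Y(\omega))\qquad\text{with }|z|\leq2^{-ct}.
\end{equation}

We call $\omega$ \emph{$(t,l)$-safe} for $w$ if
\[
 \sup_{Y\in F_{t,l}(\omega)}|a^tu(Y)v|\geq Q_l^{\delta}
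 \qquad\text{for all }0<j<d\text{ and }v\in\cV_j .
\]
This property is $\cF_{t-l}$-measurable. It does not depend on the digits of the
free entry of levels greater than $t^*$.

Let $(p,q)$ be the position of the dominating entry in the $d\times d$ matrix
$u(Y)$. Given $l$, write $Q=Q_l$ and define diagonal matrices
$h_1,h_2\in\SL_d(\R)$ as follows.
\begin{itemize}
\item $h_1$ has $Q^{-2\delta(d-1)}$ in place $p$ and $Q^{2\delta}$ elsewhere.
\item $h_2$ has $Q^{2\delta(d-1)}$ in place $q$ and $Q^{-2\delta}$ elsewhere.
\end{itemize}
On $\bigwedge^j\R^d$ with $0<j<d$, both multiply each coordinate by a factor
between $Q^{-1/4}$ and $Q^{1/4}$. The factor is at most $Q^{-2\delta}$ for $h_1$
when the index set contains $p$, and for $h_2$ when it does not contain $q$.

\begin{lemma}\label{short}
If $\omega$ is not $(t,l)$-safe, then for every $Y\in F_{t,l}(\omega)$ there is
$i\in\{1,2\}$ with $\sys(h_ia^tu(Y)\Z^d)\ll Q^{-\delta/d}$.
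\end{lemma}

\begin{proof}
Choose $v\in\cV_j$ violating safety. Let $y=a^tu(Y)v$, with coordinates $y_I$. Then
$|y|<Q^\delta$.

Move $Y$ inside the face along the dominating entry. By \eqref{rates} this replaces
$y$ by $u(xE_{e_w})y=y+xy'$, where $x$ ranges over an interval of length at least
$Q$. The nonzero coordinates of $y'$ are, up to sign, the $y_I$ with $q\in I$ and
$p\notin I$. All these vectors have norm less than $Q^\delta$, so
\begin{equation}\label{slow}
 |y_I|\leq2Q^{\delta-1}\qquad(q\in I,\ p\notin I).
\end{equation}

Now let $I$ contain neither $p$ nor $q$, and let $J$ contain both. Since $y$ is
decomposable, it satisfies the Pl\"ucker relation
\[
 y_Iy_J=\sum_{i\in I\setminus J}\pm\,y_{(I\setminus\{i\})\cup\{q\}}\;
 y_{(J\setminus\{q\})\cup\{i\}} .
\]
By \eqref{slow} we get $|y_Iy_J|\ll Q^{2\delta-1}$. Hence either all such $y_I$, or
all such $y_J$, are $\ll Q^{\delta-1/2}$. This is trivially true if one of the two
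families is empty.

In the first case, using \eqref{slow} again, every coordinate whose index set
misses $p$ is $\ll Q^{\delta-1/2}$. Therefore
\[
 |h_1y|\ll\max(Q^{\delta-2\delta},Q^{\delta-1/2+1/4})=Q^{-\delta}.
\]
In the second case every coordinate whose index set contains $q$ is
$\ll Q^{\delta-1/2}$, and in the same way $|h_2y|\ll Q^{-\delta}$. Now apply
\eqref{mink}.
\end{proof}

For $Kl\leq\sqrt t$ define the \emph{obstacle}
\[
 D(w,t,l)=\{\omega:\omega\text{ is $(t,Kl)$-safe but not $(t,l)$-safe for }w\}.
\]

\begin{lemma}\label{rare}
With $\kappa=\alpha\delta/d$ we have
$\PP(D(w,t,l)\mid\cF_{t-Kl})\ll Q_l^{-\kappa}$, uniformly in $w$, $t$ and $l$.
\end{lemma}

\begin{proof}
Fix a cell of level $t-Kl$. Since $t^*\leq t-Kl$, it determines the frozen value
and the face $F=F_{t,Kl}$. We may assume that its points are $(t,Kl)$-safe. As
$Q_{Kl}^\delta=Q_l^{1/4}$, we then have
\[
 \sup_{Y\in F}|h_ia^tu(Y)v|\geq1\qquad(i=1,2)
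\]
for all $v\in\cV_j$ with $0<j<d$. This also holds for $j=d$. The faces $F_{t,l}$ of
the points of the cell subdivide $F$. The conditional probability in question is
the proportion of $F$ filled by the unsafe ones. The claim follows from
Lemmas~\ref{short} and~\ref{lebqnd}.
\end{proof}

\subsection{The strategy}

Let $\Lambda=4N$, and take $\sigma$ so large that
$\Lambda^K2^{-\kappa\sigma\beta}\leq\frac12$. Lemma~\ref{rare} then gives
\[
 \Lambda^{Kl}\,\PP(D(w,t,l)\mid\cF_{t-Kl})\leq C_02^{-l},\qquad C_0=C_0(m,n).
\]
Since $W$ is countable, we can choose powers $l_w$ of $K$ with
$\sum_{w\in W}2C_02^{-l_w}\leq\frac12$.

We use only the obstacles $D=D(w,t,l)$ for which $w\in W$ and $l\geq l_w$ is a
power of $K$. Such an obstacle has \emph{type} $e'_w$, \emph{start}
$s(D)=t-Kl>k_0$ and \emph{deadline} $f(D)=t-l$. Obstacles are counted by their
labels $(w,t,l)$. For $e\in\cE$ and $k\geq k_0$ put
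\[
 \Psi_k^e=\sum_{s(D)<k\leq f(D)}\Lambda^{f(D)-k}\,\PP(D\mid\cF_k),\qquad
 \Phi_k^e=\sum_{s(D)\leq k\leq f(D)}\Lambda^{f(D)-k}\,\PP(D\mid\cF_k),
\]
where both sums run over obstacles of type $e$. For given $w$ and $l$, at most one
obstacle starts at level $k$. By the choice of $l_w$ we therefore have, everywhere
on $\Omega$,
\begin{equation}\label{potential}
 \Phi_k^e\leq\Psi_k^e+\tfrac12,\qquad
 \EE_\PP(\Psi_{k+1}^e\mid\cF_k)\leq\Lambda^{-1}\Phi_k^e .
\end{equation}
Let $A_k^e$ be the indicator function of $\{\Psi_k^e<\frac12\}$.

\begin{lemma}\label{strategy}
The functions $A_k^e$ form a blind strategy. A point all of whose cells are alive
lies in none of the obstacles used.
\end{lemma}

\begin{proof}
If $D(w,t,l)$ contributes to $\Psi_k^e$, then $t>k$ and
\[
 t^*\leq t-2\sqrt t\leq s(D)-\sqrt t<k-\sqrt k .
\]
The obstacle does not depend on the digits of the entry $e$ beyond level $t^*$.
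Since $\PP$ is a product measure, neither does $\PP(D\mid\cF_k)$. This proves (i).

On an alive cell of level $k$ we have $\Psi_k^e<\frac12$. This includes $k=k_0$,
where $\Psi_k^e=0$. By \eqref{potential} and Markov's inequality, the proportion of
its children with $A_{k+1}^e=0$ is at most $2/\Lambda=1/(2N)$. Summing over $e$
proves (ii).

Finally, an obstacle of type $e$ with deadline $k$ is $\cF_k$-measurable. It
contributes its indicator function to $\Psi_k^e$, so it meets no alive cell of
level $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{bounded}}

Let $\mu$ be the measure of this strategy, and fix $w\in W$. Let $l(t)$ be the
largest power of $K$ not exceeding $\sqrt t$. We first show that almost every
$\omega$ is $(t,l(t))$-safe for all large $t$.

Suppose that $\omega$ is not $(t,l(t))$-safe, and let $Q=Q_{l(t)}$. Apply
Lemma~\ref{short} to the point $Y'$ in \eqref{freeze}. Conjugation by $h_i$
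multiplies $z$ by at most $Q^{1/4}$, and $Q^{1/4}2^{-ct}\to0$. So for large $t$
there is $i$ with
\[
 \sys(h_ia^tu(Y(\omega))\Z^d)\ll Q^{-\delta/d}.
\]
By Lemma~\ref{expand}, for large $t$ and all $v\in\cV_j$ with $0<j<d$,
\[
 \sup_{Y\in B_0}|h_ia^tu(Y)v|\gg_{B_0}Q^{-1/4}2^{\tau(w)\rho\sigma t},
\]
and the right side tends to infinity. Thus Lemma~\ref{balanced}(b) applies. It
shows that the set of these $\omega$ has measure $O(Q^{-\alpha'\delta/d})$. Since
$l(t)>\sqrt t/K$, these bounds are summable in $t$. The Borel--Cantelli lemma
proves the claim.

Almost every $\omega$ also avoids all obstacles, by Lemma~\ref{strategy}. For large
$t$, safety therefore passes from $l(t)$ to $l(t)/K$, then to $l(t)/K^2$, and so on
down to $l_w$. Hence for each nonzero $v\in\Z^d$ there is
$Y''\in F_{t,l_w}(\omega)$ with $|a^tu(Y'')v|\geq1$. By \eqref{rates} and
\eqref{freeze},
\[
 a^tu(Y'')=u(Z)\,a^tu(Y(\omega)),\qquad |Z_e|\leq2^{1+\sigma\beta_el_w}
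 \ \text{ for all }e .
\]
So $\sys(a^tu(Y(\omega))\Z^d)$ is bounded away from zero, and
$Y(\omega)\in Bad(w)$. Since $W$ is countable, the theorem follows. \qed

\section{Equidistribution}

The second half of Theorem~\ref{main} uses nothing about the game except that the
strategy is blind.

\begin{theorem}\label{equi}
If $\sigma$ is large, the measure $\mu$ of any blind strategy satisfies
$Y\in Eq(w')$ almost surely.
\end{theorem}

We first rule out escape of mass. We then show that an expanding translate does not
correlate with products of functions that each ignore one entry, and that the
conditional densities of $\mu$ are built from such products. Near orthogonality of
distant scales turns this into a statement about single orbits.

Let $Y_k$ be the lower corner of the cell of level $k$ of $\omega$, and put
\[
 x_k=b^ku(Y)\Z^d,\qquad y_k=b^ku(Y_k)\Z^d .
\]
The point $y_k$ is $\cF_k$-measurable. For $L\geq0$ we have
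\begin{equation}\label{renorm}
 x_{k+L}=b^Lu(Z)y_k,\qquad Z\in R_k=\prod_e[0,\theta_e],
\end{equation}
where $\theta_e=2^{\sigma\beta_ek-\lfloor\sigma\beta_ek\rfloor}\in[1,2)$. Under
$\PP(\,\cdot\mid\cF_k)$ the matrix $Z$ is uniformly distributed in $R_k$. To simplify
notation, sums over $k<T$ start at $k=k_0$.

\subsection{Non-escape of mass}

We use the following law of large numbers, whose proof is the one used in
\cite{CE,EM}.

\begin{lemma}\label{lln}
Let $\eta_k$ be real random variables with $\sup_k\EE\eta_k^2<\infty$. Suppose that
$\EE\eta_k\eta_{k'}=0$ whenever $|k-k'|$ exceeds some constant. Then
$\frac1T\sum_{k<T}\eta_k\to0$ almost surely.
\end{lemma}

\begin{proof}
Both $T^{-2}\sum_{k<T^2}\eta_k$ and $T^{-2}\sum_{T^2\leq k<(T+1)^2}|\eta_k|$ have
second moment $O(T^{-2})$. Apply Chebyshev's inequality and the Borel--Cantelli
lemma.
\end{proof}

The next argument is the height function method of Eskin, Margulis and Mozes
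\cite{EMM}.

\begin{lemma}\label{tight}
Let $\sigma$ be large and $\mu$ balanced. For every $\varepsilon>0$ there is a
compact $\cK\subset X$ such that, almost surely, the set $\{k:y_k\notin\cK\}$ has
upper density at most $\varepsilon$.
\end{lemma}

\begin{proof}
Put $\varrho=\min\{1,c\,2^{\tau(w')\sigma/d}\sys(y_k)\}$, where $c=c(m,n)>0$ is
small. By Lemma~\ref{expand} for the unit cube and by \eqref{mink}, the map
$Z\mapsto\varrho^{-1}b\,u(Z)\,b^ku(Y_k)$ satisfies the hypothesis of
Lemma~\ref{lebqnd} on $R_k$. Hence
\[
 \PP(\sys(x_{k+1})<\varepsilon'\varrho\mid\cF_k)\ll(\varepsilon')^\alpha
 \qquad\text{for all }\varepsilon'>0 .
\]
Let $V_k=\sys(y_k)^{-\alpha/2}$. The numbers $\sys(x_{k+1})$ and $\sys(y_{k+1})$ are
comparable, and $\mu$ is balanced. So
\[
 \EE_\mu(V_{k+1}\mid\cF_k)\leq2\,\EE_\PP(V_{k+1}\mid\cF_k)\ll\varrho^{-\alpha/2}
 \ll1+2^{-\tau(w')\sigma\alpha/(2d)}V_k .
\]
For large $\sigma$ this gives $\EE_\mu(V_{k+1}\mid\cF_k)\leq\frac14V_k+C^2$ with
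$C=C(m,n)$. Thus $U_k=V_k^{1/2}$ is bounded in $L^2(\mu)$, and
$\EE_\mu(U_{k+1}\mid\cF_k)\leq\frac12U_k+C$. Apply Lemma~\ref{lln} to
$U_{k+1}-\EE_\mu(U_{k+1}\mid\cF_k)$. We get
$\limsup_T\frac1T\sum_{k<T}U_k\leq2C$ almost surely. Take
$\cK=\{x:\sys(x)^{-\alpha/4}\leq2C/\varepsilon\}$.
\end{proof}

\subsection{Products that ignore one entry in each factor}

Let $R=\prod_e[0,\theta_e]$ with $1\leq\theta_e\leq2$. A \emph{blind product} on
$R$ is a function $\prod_{e\in\cE}G_e$, where each $G_e:R\to[-1,1]$ is measurable
and does not depend on $Z_e$. A \emph{test function} is a real
$\phi\in C_c^\infty(X)$ with $|\phi|\leq1$ and $\int\phi\,dm_X=0$.

\begin{lemma}\label{box}
There is $c_0=c_0(m,n,w')>0$ with the following property. For every test function
$\phi$, compact set $\cK\subset X$, $y\in\cK$, $T\geq0$ and blind product $G$ on $R$,
\[
 \Bigl|\int_R\phi(g_{w'}^Tu(Z)y)\,G(Z)\,dZ\Bigr|\ll_{\phi,\cK,w'}2^{-c_0T}.
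\]
\end{lemma}

It is essential that $c_0$ depends on neither $\phi$ nor $\cK$.

\begin{proof}
Call the integral $I$, and number the entries $1,\dots,N$. Extend $G_e$ to $\cM$,
still independent of $Z_e$, by letting it vanish when $Z_{e'}\notin[0,\theta_{e'}]$
for some $e'\neq e$. Since $N\geq2$, the product vanishes off $R$.

Put $A=2^{N+1}\ell$ and $M=(2A+1)/c_1$. Let $H=2^{cT}$ and $H_j=H^{M^j}$ for
$0\leq j\leq N$. Here $c=c(m,n,w')>0$ is so small that
\begin{equation}\label{choice}
 H_N\leq2^{\beta T},\qquad H_N^A\,2^{-c_1\tau(w')T}\leq H^{-1}.
\end{equation}
Let $\xi$ be uniformly distributed in $\prod_e[0,H_e]$. Translate the variable of
integration by $(2^{-\beta_eT}\xi_e)_e\in[0,1]^N$ and average over $\xi$. This gives
\[
 I=\int_{[-1,2]^N}\EE_\xi\Bigl[\phi\bigl(u(\xi)g_{w'}^Tu(Z)y\bigr)
 \prod_eG_{e,Z}(\xi)\Bigr]dZ,
\]
where $|G_{e,Z}|\leq1$ and $G_{e,Z}$ does not depend on $\xi_e$.

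Let $\xi^0,\xi^1$ be independent copies of $\xi$. Define $\phi_0=\phi$ and
\[
 \phi_j(x)=\phi_{j-1}\bigl(u(\xi_j^0E_j)x\bigr)\,\phi_{j-1}\bigl(u(\xi_j^1E_j)x\bigr)
 \qquad(1\leq j\leq N).
\]
We apply the Cauchy--Schwarz inequality once for each entry, removing the factor
that does not depend on it. The result is the box norm inequality
\[
 \Bigl|\EE_\xi\Bigl[\phi(u(\xi)x)\prod_eG_{e,Z}(\xi)\Bigr]\Bigr|^{2^N}
 \leq\EE_{\xi^0,\xi^1}\,\phi_N(x)\qquad(x\in X).
\]
In particular the right side is nonnegative. Fix $\psi\in C_c^\infty(\cM)$ with
$\psi\geq0$ and $\psi=1$ on $[-1,2]^N$. By H\"older's inequality,
\[
 |I|^{2^N}\ll\EE_{\xi^0,\xi^1}\int\psi(Z)\,\phi_N(g_{w'}^Tu(Z)y)\,dZ .
\]

The function $\phi_j$ is a product of $2^j$ translates of $\phi$ by elements
$u(\cdot)$ with entries at most $H_j$. The adjoint action of such an element has
norm $\ll H_j^2$. Hence $\cS(\phi_j)\ll_\phi H_j^A$. By Theorem~\ref{mixing}(b) and
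\eqref{choice},
\[
 |I|^{2^N}\ll_{\phi,\cK}\EE\Bigl|\int\phi_N\,dm_X\Bigr|+H^{-1}.
\]
By Theorem~\ref{mixing}(a) and $|\phi_{j-1}|\leq1$,
\[
 \Bigl|\int\phi_j\,dm_X\Bigr|\leq\Bigl|\int\phi_{j-1}\,dm_X\Bigr|
 +O_\phi\bigl((1+|\xi_j^0-\xi_j^1|)^{-c_1}H_{j-1}^{2A}\bigr).
\]
The error term has expectation $\ll_\phi H_j^{-c_1}H_{j-1}^{2A}\leq H^{-1}$. Since
$\int\phi_0\,dm_X=0$, induction gives $\EE|\int\phi_N\,dm_X|\ll_\phi H^{-1}$. The
lemma follows with $c_0=c/2^N$.
\end{proof}

Let $\mu$ be the measure of a blind strategy, and fix an alive cell $B$ of level
$k$. Let $\Gamma$ be the density of $\mu(\,\cdot\mid B)$ with respect to
$\PP(\,\cdot\mid B)$ on the algebra $\cF_{k+2L}$. By \eqref{renorm} we may regard
$\Gamma$ as a function of $Z\in R_k$.

\begin{lemma}\label{density}
If $L\geq1$ and $k\geq4L^2$, there is a finite linear combination $\Gamma'$ of
blind products such that $|\Gamma-\Gamma'|\leq\Gamma/(4L)$, and the absolute values
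of the coefficients sum to at most $2^{14L}$.
\end{lemma}

\begin{proof}
For a finite linear combination of blind products, let $\|\cdot\|_*$ be the infimum
of the sum of the absolute values of the coefficients, over all representations. A
product of blind products is again one, so $\|\cdot\|_*$ is submultiplicative.

For $1\leq i\leq2L$ put
\[
 A_i=\prod_eA_{k+i}^e,\qquad z_i=\EE_\PP(A_i\mid\cF_{k+i-1}).
\]
We have $k+i-\sqrt{k+i}\leq k$. By property (i), the function $A_{k+i}^e$ on $B$
does not depend on $Z_e$. So $A_i$ is a blind product. It remains one when the
digits of level $k+i$ are given fixed values. Thus $z_i$ is an average of blind
products, and $\|1-z_i\|_*\leq2$.

Where all $A_i$ equal $1$, property (ii) gives $z_i\geq\frac12$, and
$\Gamma=\prod_iz_i^{-1}$. Elsewhere $\Gamma=0$. Expanding in geometric series,
\[
 \Gamma=\sum_{j_1,\dots,j_{2L}\geq0}\ \prod_{i=1}^{2L}A_i(1-z_i)^{j_i}.
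\]
Let $\Gamma'$ be the part of the sum with $\sum j_i\leq6L$. It has
$\binom{8L}{2L}<2^{8L}$ terms, each of norm at most $2^{6L}$. This gives the bound
on the coefficients.

At a point with $\Gamma>0$, the ratio $(\Gamma-\Gamma')/\Gamma$ is the probability
that $\sum j_i>6L$, where the $j_i$ are independent and take the value $j$ with
probability $z_i(1-z_i)^j$. Each has mean at most $1$ and variance at most $2$. By
Chebyshev's inequality this probability is at most $4L/(4L)^2=1/(4L)$. Where
$\Gamma=0$, also $\Gamma'=0$.
\end{proof}

\subsection{The Chaika--Eskin argument}

\begin{proof}[Proof of Theorem~\ref{equi}]
We require $c_0\sigma\geq15$, in addition to the condition of Lemma~\ref{tight}. Fix
a test function $\phi$, a compact set $\cK$ and $L\geq1$. Put
\[
 \zeta_k=\phi\bigl(b^{k+L}u(Y_{k+2L})\Z^d\bigr).
\]
This is $\cF_{k+2L}$-measurable, and at every point of $\Omega$
\begin{equation}\label{approx}
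 |\zeta_k-\phi(x_{k+L})|\ll_\phi2^{-\sigma\beta L}.
\end{equation}
Suppose that $k\geq4L^2$ and $y_k\in\cK$. By \eqref{renorm} and \eqref{approx},
\[
 \EE_\mu(\zeta_k\mid\cF_k)=\frac1{|R_k|}\int_{R_k}\phi(b^Lu(Z)y_k)\,\Gamma(Z)\,dZ
 +O_\phi(2^{-\sigma\beta L}).
\]
We apply Lemma~\ref{density}, and then Lemma~\ref{box} with $T=\sigma L$. This gives
\begin{equation}\label{cond}
 |\EE_\mu(\zeta_k\mid\cF_k)|\ll_{\phi,\cK,w'}
 2^{14L-c_0\sigma L}+L^{-1}+2^{-\sigma\beta L}\ll_{w'}L^{-1}.
\end{equation}

The variables $\eta_k=\zeta_k-\EE_\mu(\zeta_k\mid\cF_k)$ are bounded. If
$k'\geq k+2L$, then $\eta_k$ is $\cF_{k'}$-measurable, so it is orthogonal to
$\eta_{k'}$. By Lemma~\ref{lln} their averages tend to zero almost surely.

Choose $\cK$ for a given $\varepsilon$ as in Lemma~\ref{tight}. Then \eqref{approx}
and \eqref{cond} show that almost surely
\[
 \limsup_{T\to\infty}\Bigl|\frac1T\sum_{k<T}\phi(x_k)\Bigr|
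 \leq\varepsilon+O_{\phi,\cK,w'}(L^{-1}).
\]
Letting first $L\to\infty$ and then $\varepsilon\to0$, we see that the averages of
$\phi$ tend to zero almost surely.

Fix a real $\phi_*\in C_c^\infty(X)$ with integral $1$. Apply the above to suitable
multiples of $\varphi-(\int\varphi\,dm_X)\phi_*$, where $\varphi$ runs through a
countable family of real functions in $C_c^\infty(X)$ that determines Radon
measures. Almost surely, every weak$^*$ limit of $\frac1T\sum_{k<T}\delta_{x_k}$ is
then a multiple of $m_X$. By Lemma~\ref{tight} and \eqref{renorm} it is a
probability measure, so it equals $m_X$. Finally, for $\varphi\in C_c(X)$ apply
this to $\sigma^{-1}\int_0^\sigma\varphi(g_{w'}^tx)\,dt$. This gives
equidistribution in continuous time.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $O\subset\cM$ be a nonempty open set and let $\sigma$ be large. Choose the cell
$B_0$ inside $O$. Let $\mu$ be the measure of the blind strategy from
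Theorem~\ref{bounded}. By that theorem and Theorem~\ref{equi}, almost surely
\[
 Y\in O\cap Eq(w')\cap\bigcap_{w\in W}Bad(w).
\]
By Lemma~\ref{balanced}(a) this set has dimension at least $mn-1/(\sigma\beta)$.
Letting $\sigma\to\infty$ proves the theorem. \qed

\section{Concluding remarks}

We have shown that countably many weights can be made badly approximable, and any
one other weight equidistributing, on a set of full dimension. Two questions are
not settled here.

First, the order in which the digits are chosen is dictated by $w'$, so the
argument handles one equidistributing weight at a time. Is
$\bigcap_{w'\in W'}Eq(w')\cap\bigcap_{w\in W}Bad(w)$ thick for any two disjoint
countable sets $W$ and $W'$?

Second, our strategy is played against a random choice of digits. It proves the
intersection property in Theorem~\ref{schmidt}, but we do not claim the hyperplane
absolute winning property conjectured in \cite{AGK}.

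\begin{thebibliography}{99}

\bibitem{An} J. An, \emph{2-dimensional badly approximable vectors and Schmidt's
game}, Duke Math. J. 165 (2016).

\bibitem{AGK} J. An, L. Guan and D. Kleinbock, \emph{Bounded orbits of
diagonalizable flows on $\SL_3(\R)/\SL_3(\Z)$}, Int. Math. Res. Not. (2015).

\bibitem{BPV} D. Badziahin, A. Pollington and S. Velani, \emph{On a problem in
simultaneous Diophantine approximation: Schmidt's conjecture}, Ann. of Math. 174
(2011), 1837--1883.

\bibitem{B} V. Beresnevich, \emph{Badly approximable points on manifolds}, Invent.
Math. 202 (2015).

\bibitem{BNY} V. Beresnevich, E. Nesharim and L. Yang, \emph{$\mathbf{Bad}(\mathbf w)$
is hyperplane absolute winning}, Geom. Funct. Anal. 31 (2021).

\bibitem{BET} V. Bergelson, M. Einsiedler and J. Tseng, \emph{Simultaneous dense and
nondense orbits for commuting maps}, arXiv:1309.4823.

\bibitem{BG} M. Bj\"orklund and A. Gorodnik, \emph{Central limit theorems for
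Diophantine approximants}, Math. Ann. 374 (2019).

\bibitem{CE} J. Chaika and A. Eskin, \emph{Every flat surface is Birkhoff and
Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015).

\bibitem{EM} M. Einsiedler and A. Maier, \emph{Simultaneous equidistributing and
nondense points for noncommuting toral automorphisms}, arXiv:1510.03324.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics
in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem{G} W. T. Gowers, \emph{Hypergraph regularity and the multidimensional
Szemer\'edi theorem}, Ann. of Math. 166 (2007).

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Equidistribution from fractal
measures}, Invent. Math. 202 (2015).

\bibitem{K} D. Kleinbock, \emph{Flows on homogeneous spaces and Diophantine
properties of matrices}, Duke Math. J. 95 (1998).

\bibitem{KM1} D. Kleinbock and G. Margulis, \emph{Flows on homogeneous spaces and
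Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

\bibitem{KM2} D. Kleinbock and G. Margulis, \emph{Logarithm laws for flows on
homogeneous spaces}, Invent. Math. 138 (1999).

\bibitem{KM3} D. Kleinbock and G. Margulis, \emph{On effective equidistribution of
expanding translates of certain orbits in the space of lattices}, in: Number Theory,
Analysis and Geometry, Springer, 2012.

\bibitem{KT} D. Kleinbock and G. Tomanov, \emph{Flows on $S$-arithmetic homogeneous
spaces and applications to metric Diophantine approximation}, Comment. Math. Helv.
82 (2007).

\bibitem{KW1} D. Kleinbock and B. Weiss, \emph{Dirichlet's theorem on Diophantine
approximation and homogeneous flows}, J. Mod. Dyn. 2 (2008).

\bibitem{KW2} D. Kleinbock and B. Weiss, \emph{Modified Schmidt games and Diophantine
approximation with weights}, Adv. Math. 223 (2010), 1276--1298.

\bibitem{LM} B. Lytle and A. Maier, \emph{Simultaneous dense and nondense orbits for
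noncommuting toral endomorphisms}, arXiv:1407.4014.

\bibitem{PS} Y. Peres and W. Schlag, \emph{Two Erd\H{o}s problems on lacunary
sequences: chromatic number and Diophantine approximation}, Bull. Lond. Math. Soc.
42 (2010).

\bibitem{S} W. M. Schmidt, \emph{Open problems in Diophantine approximation}, in:
Approximations diophantiennes et nombres transcendants (Luminy, 1982),
Birkh\"auser, 1983.

\bibitem{ST} R. Shi and J. Tseng, \emph{Simultaneous dense and nondense orbits and
the space of lattices}, arXiv:1408.3572.

\bibitem{V} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and
subconvexity}, Ann. of Math. 172 (2010).

\bibitem{Y} L. Yang, \emph{Badly approximable points on manifolds and unipotent
orbits in homogeneous spaces}, Geom. Funct. Anal. 29 (2019).

\end{thebibliography}
\end{document}
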